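\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\wH}{\widehat H}
\newcommand{\tR}{\widetilde R}

\begin{document}

\title{The golden identity characterizes planar cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Agol and Krushkal that the flow polynomial of a bridgeless cubic graph satisfies a golden inequality, with equality precisely for planar graphs. In particular, the converse of Tutte's golden identity holds. We find the least possible defect of a connected non-planar graph with a given number of vertices, and show that the normalized defect is minor-monotone on $3$-connected cubic graphs.

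The proof compares a graph with boundary to its double. The same construction extends the golden identity for the Yamada polynomial from cubic ribbon graphs in $\mathbb R^3$ to ribbon graphs with vertices of arbitrary degrees.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the flow and Yamada polynomials at special values related to the golden ratio $\phi=(1+\sqrt5)/2$. Tutte \cite{T1,T2} discovered that the flow polynomial of a planar cubic graph $G$ with $E$ edges obeys the \emph{golden identity}
\begin{equation}\label{golden}
F_G(\phi+2)=\phi^E\,F_G(\phi+1)^2 .
\end{equation}
The Galois conjugates of $\phi+2$ and $\phi+1$ are
\[
z=\frac{5-\sqrt5}{2},\qquad w=\frac{3-\sqrt5}{2},
\]
so (\ref{golden}) is equivalent to the vanishing of the \emph{defect}
\begin{equation}\label{defect}
\Delta(G)=(-\phi)^E\,F_G(z)-F_G(w)^2 .
\end{equation}
Fendley and Krushkal explained Tutte's identity in terms of topological quantum field theory \cite{FK1} and found a version for graphs on the torus \cite{FK2}. Agol and Krushkal \cite{AK2} extended it to the Yamada polynomial of cubic ribbon graphs in $\mathbb R^3$.

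For abstract graphs, Agol and Krushkal conjectured that $\Delta(G)\ge0$ for every bridgeless cubic graph, with equality only in the planar case \cite[Conjecture 1.1]{AK2}; see also \cite[Section 5]{AK1}. They proved this for a particular family of graphs with one crossing \cite[Section 5]{AK2}. We know of no further progress, although an analogous criterion for virtual spatial graphs has been shown to fail \cite{MM}. Our main result is the full conjecture, with an optimal bound.

\begin{theorem}\label{main}
Let $G$ be a bridgeless cubic graph with $V$ vertices and $E$ edges. Then
\[
(-\phi)^E\,F_G\big((5-\sqrt5)/2\big)\ \ge\ F_G\big((3-\sqrt5)/2\big)^2,
\]
and equality holds if and only if $G$ is planar. If $G$ is connected and non-planar, then $\Delta(G)\ge 2\phi^{V-5}$, and this bound is attained for every even $V\ge6$.
\end{theorem}

\begin{cor}\label{converse}
A bridgeless cubic graph satisfies Tutte's identity {\rm(\ref{golden})} if and only if it is planar. In particular, the flow polynomial of a connected bridgeless cubic graph determines whether the graph is planar.
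\end{cor}

Loops and multiple edges are allowed throughout, except that $3$-connected graphs are understood to be simple. For the latter, the defect has a monotonicity property.

\begin{theorem}\label{monotone}
Let $G$ and $K$ be $3$-connected cubic graphs such that $G$ contains a subdivision of $K$ (equivalently, $K$ is a minor of $G$). Then
\[
\phi^{-E(G)}\Delta(G)\ \ge\ \phi^{-E(K)}\Delta(K).
\]
In particular, a non-planar $3$-connected cubic graph with $E$ edges has $\Delta(G)\ge2\phi^{E-8}$.
\end{theorem}

The square in (\ref{defect}) makes a direct induction awkward. We regard it as a single value of the flow polynomial of a doubled graph, and prove a more general statement. A \emph{graph with boundary} is a connected graph $H$ whose vertices have degree $1$ or $3$, with at least one of degree $1$. Let $\wH$ be obtained by identifying all the univalent vertices. Let $DH$ be the \emph{double}, the union of two copies of $H$ glued along their univalent vertices.

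\begin{theorem}\label{doubling}
Let $H$ be a graph with boundary which has $v$ trivalent vertices and $E$ edges. Then
\[
(-1)^{v+1}(-\phi)^E\,F_{\wH}(z)\ \ge\ |F_{DH}(w)| .
\]
If $\wH$ is bridgeless, equality holds if and only if $\wH$ is planar.
\end{theorem}

Doubling also removes the restriction to cubic graphs from the main identity of \cite{AK2}. Theorem \ref{yamada} expresses the Yamada polynomial of an arbitrary ribbon graph at $e^{\pi i/5}$ through the Yamada polynomial of its double at $e^{-2\pi i/5}$.

One question from \cite{AK1,AK2} is not settled here. It is also conjectured there that $F_G(\phi+2)\le\phi^EF_G(\phi+1)^2$ for cubic graphs. Corollary \ref{converse} proves the conjectured description of the equality case, but we do not determine the sign of the difference.

Two ingredients come from earlier work. The first is the one-sided form of Tutte's linear relation, due to Agol and Krushkal \cite[Lemma 3.3]{AK1}. The second is induction over graphs with one vertex of high degree, used by Jackson \cite{J} to locate flow roots and, in dual form, by Birkhoff and Lewis \cite{BL}. The new step is to apply the linear inequality to $DH$ along an edge crossing the mirror. With the right normalization, this matches contraction-deletion in $\wH$ term by term.

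Section \ref{background} fixes notation. The inequality is proved in Section \ref{inequality}. Section \ref{planarity} treats non-planar graphs and completes the proofs of the results above. The Yamada polynomial is the subject of Section \ref{spatial}.

\section{Graph polynomials and graphs with boundary}\label{background}

This section collects the standard facts that we need and introduces the two quantities to be compared.

\subsection{The flow polynomial}
For a positive integer $Q$, the value $F_G(Q)$ is the number of nowhere-zero $\mathbb Z/Q$-flows on $G$. It equals $1$ if $G$ has no edges, and
\begin{equation}\label{cd}
F_G=F_{G/e}-F_{G\smallsetminus e}\ \ \text{($e$ not a loop)},\qquad
F_G=(Q-1)F_{G\smallsetminus e}\ \ \text{($e$ a loop)}.
\end{equation}
The polynomial $F_G$ vanishes if $G$ has a bridge. It is unchanged by subdividing edges, and is multiplicative under disjoint union. For connected $G$ it equals $(-1)^{E-V+1}T_G(0,1-Q)$, where the Tutte polynomial $T_G$ has non-negative coefficients. Hence
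\begin{equation}\label{sign}
(-1)^{E-V+1}F_G(w)\ge0\qquad\text{for connected }G.
\end{equation}
Suppose the vertices of $G$ are divided into two parts joined by exactly $k$ edges. Let $G_1,G_2$ be obtained by collapsing one part or the other to a point. Then (see for example \cite{J})
\begin{equation}\label{cuts}
F_G=\frac{F_{G_1}F_{G_2}}{Q-1}\quad(k=2),\qquad
F_G=\frac{F_{G_1}F_{G_2}}{(Q-1)(Q-2)}\quad(k=3).
\end{equation}
We will repeatedly use $\phi^2=\phi+1$ and
\[
w-1=-\phi^{-1},\qquad w-2=-\phi,\qquad z-1=\phi^{-2},\qquad z-2=-\phi^{-1}.
\]

\subsection{Graphs with boundary}
Let $H$ be a graph with boundary, with $n\ge1$ univalent vertices, $v$ trivalent vertices and $E=(3v+n)/2$ edges. An edge is a \emph{boundary edge} if it has a univalent endpoint, and is \emph{internal} otherwise. Put
\begin{equation}\label{AB}
A(H)=(-1)^{v+1}(-\phi)^E\,F_{\wH}(z),\qquad B(H)=(-1)^{v+1}F_{DH}(w).
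\end{equation}
The connected graph $DH$ has $2E$ edges and $2v+n$ vertices, and the difference of these numbers is $v$. By (\ref{sign}),
\[
B(H)=|F_{DH}(w)|.
\]
So the inequality in Theorem \ref{doubling} says that $A(H)\ge B(H)$.

\begin{lem}\label{closed}
Suppose $n\in\{2,3\}$ and $v>0$, so that $\wH$ is a cubic graph $G$ with $v+n-2$ vertices, with one edge subdivided if $n=2$. Then
\[
A(H)=\phi^{3-n}(-\phi)^{E(G)}F_G(z),\qquad B(H)=\phi^{3-n}F_G(w)^2 .
\]
In particular, $A(H)-B(H)=\phi^{3-n}\Delta(G)$.
\end{lem}

\begin{proof}
If $n=2$, then $v$ is even, $E=E(G)+1$, and $F_{DH}(w)=F_G(w)^2/(w-1)=-\phi F_G(w)^2$ by (\ref{cuts}). If $n=3$, then $v$ is odd, $E=E(G)$, and $F_{DH}(w)=F_G(w)^2$ because $(w-1)(w-2)=1$. Substitute in (\ref{AB}).
\end{proof}

\subsection{The Yamada polynomial}\label{yamadadef}
This subsection is needed only in Section \ref{spatial}. Ribbon graphs in $\mathbb R^3$ are given by planar diagrams, thickened in the plane of the diagram. Let $R_G(q)$ be the Yamada polynomial \cite{Ya}, an isotopy invariant of ribbon graphs, normalized as in \cite{AK2}. We work with $\tR_G=(-1)^{V-E}R_G$.

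For a diagram without crossings, $\tR_G(q)=F_G(q+2+q^{-1})$. A crossing is resolved by the rule
\begin{equation}\label{skein}
\tR_{G}=q\,\tR_{G_+}+q^{-1}\tR_{G_-}-\tR_{G_\bullet},
\end{equation}
where $G_\pm$ are the two smoothings and $G_\bullet$ has a $4$-valent vertex in place of the crossing. Consequently, a local linear relation for the flow polynomial of planar graphs also holds for $\tR$, in any disk free of crossings. Turning a diagram over, by a rotation through $\pi$ about a line in its plane, preserves (\ref{skein}) and hence $\tR$.

\section{The golden inequality}\label{inequality}

The goal of this section is the inequality $A(H)\ge B(H)$. We begin with the linear inequality of \cite[Lemma 3.3]{AK1}. Its proof is included because we need the precise connectivity hypothesis and a criterion for equality.

Let $\Gamma$ be a graph with four marked vertices $a,b,a',b'$, not necessarily distinct. Define three graphs by adding to $\Gamma$ the following:
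\begin{itemize}
\item[$\Gamma_0$:] two new vertices $u,u'$ and the edges $ua$, $ub$, $uu'$, $u'a'$, $u'b'$;
\item[$\Gamma_1$:] the edges $aa'$ and $bb'$;
\item[$\Gamma_2$:] the edges $ab$ and $a'b'$.
\end{itemize}
Set
\[
\Lambda(\Gamma)=(-1)^{E(\Gamma)-V(\Gamma)}\big(F_{\Gamma_0}(w)+\phi\,F_{\Gamma_1}(w)+\phi^2F_{\Gamma_2}(w)\big).
\]

\begin{lem}\label{linear}
Suppose every component of $\Gamma$ contains a marked vertex. Then $\Lambda(\Gamma)\le0$. Moreover, $\Lambda(\Gamma)=0$ unless $\Gamma$ contains two vertex-disjoint paths, possibly of length zero, joining $a$ to $b'$ and $b$ to $a'$.
\end{lem}

\begin{proof}
We use induction on the number of edges of $\Gamma$. Suppose there are none. If some vertex carries exactly one mark, then each $\Gamma_i$ has a bridge and $\Lambda=0$. The remaining cases are these:
\[
\begin{array}{c|ccc|c}
 & F_{\Gamma_0} & F_{\Gamma_1} & F_{\Gamma_2} & \Lambda\\ \hline
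a=b=a'=b' & (Q-1)(Q-2)^2 & (Q-1)^2 & (Q-1)^2 & 0\\
a=b\ne a'=b' & 0 & Q-1 & (Q-1)^2 & 0\\
a=a'\ne b=b' & (Q-1)(Q-2) & (Q-1)^2 & Q-1 & 0\\
a=b'\ne b=a' & (Q-1)(Q-2) & Q-1 & Q-1 & -\phi
\end{array}
\]
Both assertions hold in each case.

Now let $e$ be an edge of $\Gamma$. If $e$ is a loop, then $\Lambda(\Gamma)=(1-w)\Lambda(\Gamma\smallsetminus e)$, and $1-w>0$. If $\Gamma\smallsetminus e$ has a component without marks, then $e$ is a bridge of each $\Gamma_i$ and $\Lambda(\Gamma)=0$. Otherwise both $\Gamma/e$ and $\Gamma\smallsetminus e$ satisfy the hypothesis, and (\ref{cd}) gives
\[
\Lambda(\Gamma)=\Lambda(\Gamma/e)+\Lambda(\Gamma\smallsetminus e).
\]
Disjoint paths in $\Gamma/e$ or $\Gamma\smallsetminus e$ give disjoint paths in $\Gamma$, so both assertions follow by induction.
\end{proof}

Next we give two ways of simplifying a graph with boundary. Both keep the graphs connected, which is essential for the signs.

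\begin{lem}\label{bridge}
Suppose an internal edge $e$ is a bridge of $H$. Let $H_1,H_2$ be the graphs with boundary obtained by cutting $e$ at its midpoint. Then
\[
A(H)=\phi\,A(H_1)A(H_2),\qquad B(H)=\phi\,B(H_1)B(H_2).
\]
\end{lem}

\begin{proof}
Let $Q$ be prime. Then $F_{\wH}(Q)$ counts assignments of non-zero residues to the oriented edges of $H$ which are conserved at every trivalent vertex; conservation at the one remaining vertex of $\wH$ is automatic. Multiplication by units shows that each non-zero value on $e$ occurs in exactly $F_{\wH_i}(Q)/(Q-1)$ of the assignments for $H_i$. Therefore $F_{\wH}=F_{\wH_1}F_{\wH_2}/(Q-1)$ as polynomials.

The two copies of $e$ form a $2$-edge cut of $DH$, so also $F_{DH}=F_{DH_1}F_{DH_2}/(Q-1)$. We have $v=v_1+v_2$ and $E=E_1+E_2-1$. The constants in the two formulas are therefore $-(-\phi)^{-1}/(z-1)=\phi$ and $-1/(w-1)=\phi$.
\end{proof}

Suppose now that $n\ge2$, and that $\ell$ is a boundary edge with a trivalent endpoint $u$ lying on a cycle of $H$. This cycle is not a loop, since otherwise $n=1$. Let $ua$ and $ub$ be its edges at $u$, where possibly $a=b$. Remove $u$, its three edges, and the univalent endpoint of $\ell$. What remains is connected, thanks to the rest of the cycle. From it form
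\begin{itemize}
\item[$H'$:] by attaching a new boundary edge at $a$ and another at $b$;
\item[$H''$:] by adding an edge $ab$.
\end{itemize}
Both are graphs with boundary having $v-1$ trivalent vertices. They have $E-1$ and $E-2$ edges, respectively.

\begin{lem}\label{step}
In this situation,
\begin{align}
A(H)&=\phi\,A(H')+\phi^2A(H''),\label{Arec}\\
B(H)&\le\phi\,B(H')+\phi^2B(H'').\label{Brec}
\end{align}
If $\wH$ is planar, then {\rm(\ref{Brec})} is an equality.
\end{lem}

\begin{proof}
The graph $\wH/\ell$ is $\widehat{H'}$, and $\wH\smallsetminus\ell$ is a subdivision of $\widehat{H''}$. Hence $F_{\wH}=F_{\widehat{H'}}-F_{\widehat{H''}}$. Multiplying by $(-1)^{v+1}(-\phi)^E$ gives (\ref{Arec}).

In $DH$, denote the mirror images of $u,a,b$ by $u',a',b'$. The two copies of $\ell$ form a path of length two from $u$ to $u'$. Let $\Gamma$ be obtained from $DH$ by deleting the three vertices of this path and the six edges incident to them. Up to subdivision,
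\[
\Gamma_0=DH,\qquad \Gamma_1=DH',\qquad \Gamma_2=DH'' .
\]
Every component of $\Gamma$ contains a marked vertex because $DH$ is connected. Since $E(\Gamma)-V(\Gamma)=v-3$, we have
\[
\Lambda(\Gamma)=B(H)-\phi\,B(H')-\phi^2B(H''),
\]
and (\ref{Brec}) follows from Lemma \ref{linear}.

If $\wH$ is planar, then $H$ embeds in a disk with its univalent vertices on the boundary circle. Reflection gives an embedding of $DH$ in the sphere. The edges $ua$, $ub$, $u'b'$, $u'a'$ leave a disk neighborhood of the path from $u$ to $u'$ in this cyclic order. By the Jordan curve theorem, $\Gamma$ has no disjoint paths from $a$ to $b'$ and from $b$ to $a'$. Thus $\Lambda(\Gamma)=0$.
\end{proof}

\begin{prop}\label{weak}
For every graph with boundary $H$:
\begin{enumerate}
\item $A(H)\ge B(H)\ge0$;
\item if $\wH$ is planar, then $A(H)=B(H)$;
\item if $\wH$ is bridgeless, then $A(H)\ge\phi^{v-1}$.
\end{enumerate}
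\end{prop}

\begin{proof}
We already know that $B(H)\ge0$, and we argue by induction on $v$. If $n=1$, then $\wH$ and $DH$ have bridges, so $A=B=0$. Assume $n\ge2$.

Suppose $H$ has no internal edges. Then it is a single edge or a tripod. In the first case
\[
A=\phi(z-1)=\phi^{-1}=1-w=B,
\]
and in the second
\[
A=-\phi^3(z-1)(z-2)=1=(w-1)(w-2)=B.
\]

Suppose an internal edge is a bridge of $H$. Then (1) follows from Lemma \ref{bridge} and induction. If $\wH$ has a bridge, then $A=0$, so $B=0$ and we are done. Otherwise each side of the cut edge contains a univalent vertex of $H$. Each $\wH_i$ is then obtained from $\wH$ by contracting edges and deleting loops, so it is bridgeless, and planar if $\wH$ is. Lemma \ref{bridge} now gives (2) and (3).

Finally, suppose $H$ has internal edges and none is a bridge. Let $u$ be the trivalent endpoint of a boundary edge $\ell$. Some internal edge is incident to $u$, so $u$ lies on a cycle and Lemma \ref{step} applies. It gives (1) by induction. It gives (2) because $\widehat{H'}$ and $\widehat{H''}$ are minors of $\wH$. For (3), note that $\widehat{H'}=\wH/\ell$ is bridgeless, so $A(H)\ge\phi A(H')\ge\phi^{v-1}$.
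\end{proof}

Let $G$ be a connected bridgeless cubic graph with $V$ vertices. Cutting one edge at its midpoint gives a graph with boundary with $n=2$ and $v=V$. By Lemma \ref{closed} and Proposition \ref{weak},
\begin{equation}\label{closedineq}
\Delta(G)\ge0,\qquad (-\phi)^EF_G(z)\ge\phi^{V-2}>0,
\end{equation}
and $\Delta(G)=0$ if $G$ is planar. The last statement is Tutte's identity, which we have not assumed.

\section{The defect of non-planar graphs}\label{planarity}

In this section we show that a subdivision of $K_{3,3}$ forces strict inequality. The flow polynomial of $K_{3,3}$ is $(Q-1)(Q-2)(Q^2-6Q+10)$. Its values at $z$ and $w$ are $-\sqrt5\,\phi^{-2}$ and $3\phi^2$, so
\begin{equation}\label{K33}
\Delta(K_{3,3})=\sqrt5\,\phi^7-9\phi^4=2\phi .
\end{equation}
For an edge $e$ of a $3$-connected cubic graph $G$, write $G\ominus e$ for the cubic graph obtained by deleting $e$ and suppressing its two endpoints.

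\begin{lem}\label{edge}
If $G$ is a $3$-connected cubic graph, then $\Delta(G)\ge\phi^3\Delta(G\ominus e)$ for every edge $e$.
\end{lem}

\begin{proof}
Let $e=up$. Split $p$ into three univalent vertices, obtaining a graph with boundary $H$ with $\wH=G$. Since $G-p$ is $2$-connected, $u$ lies on a cycle of $H$, and Lemma \ref{step} applies with $\ell=e$. The graph $H''$ has two univalent vertices, and $\widehat{H''}$ is a subdivision of $G\ominus e$. Using Lemma \ref{closed} and $A(H')\ge B(H')$, we get
\[
\Delta(G)=A(H)-B(H)\ge\phi^2\big(A(H'')-B(H'')\big)=\phi^3\Delta(G\ominus e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{monotone}]
We enlarge the subdivision of $K$ one path at a time, as in \cite{BG}. Let $J$ be a proper subgraph of $G$ which is a subdivision of a $3$-connected cubic graph $L$. Since $G$ is connected and cubic, $J$ has a vertex of degree two. So some edge of $L$ corresponds to a path $P\subset J$ with an interior vertex.

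Deleting the two ends of $P$ does not disconnect $G$. Take a shortest path, avoiding these ends, from the interior of $P$ to a vertex of $J$ outside $P$. It meets $J$ only at its endpoints, and both have degree two in $J$ because $G$ is cubic. Adding it to $J$ gives a subdivision of a graph $L^+$, formed from $L$ by subdividing two distinct edges and joining the new vertices by an edge $e$. This operation is well known to preserve $3$-connectivity \cite{BG}. Since $L=L^+\ominus e$ and $E(L^+)=E(L)+3$, Lemma \ref{edge} gives
\[
\phi^{-E(L^+)}\Delta(L^+)\ge\phi^{-E(L)}\Delta(L).
\]
Starting at $L=K$ and repeating until $J=G$ proves the first statement. The second follows from Kuratowski's theorem and (\ref{K33}).
\end{proof}

\begin{prop}\label{strict}
If $H$ is a graph with boundary and $\wH$ is bridgeless and non-planar, then
\[
A(H)-B(H)\ge2\phi^{v-4}.
\]
\end{prop}

\begin{proof}
We use induction on $v$. Note that $n\ge2$ and that $H$ has internal edges.

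\emph{Case 1: an internal edge is a bridge of $H$.} As in the proof of Proposition \ref{weak}, both $\wH_1$ and $\wH_2$ are bridgeless. They are not both planar. Otherwise we could glue their embeddings at the distinguished vertices, with the two halves of the cut edge next to each other, and rejoin these halves to embed $\wH$. Say $\wH_1$ is non-planar. By Lemma \ref{bridge}, Proposition \ref{weak} and induction,
\[
A(H)-B(H)\ge\phi\,\big(A(H_1)-B(H_1)\big)A(H_2)\ge\phi\cdot2\phi^{v_1-4}\cdot\phi^{v_2-1}=2\phi^{v-4}.
\]

\emph{Case 2: no internal edge is a bridge of $H$, and $n\ge4$.} Only one vertex of $\wH$ has degree greater than three, so by Kuratowski's theorem $\wH$ contains a subdivision of $K_{3,3}$. This subdivision uses at most three boundary edges. Apply Lemma \ref{step} to a boundary edge that it does not use. Then $\widehat{H''}$ is non-planar. It is also bridgeless, since $H''$ has at least three boundary edges and no internal bridge. By Proposition \ref{weak} and induction,
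\[
A(H)-B(H)\ge\phi^2\big(A(H'')-B(H'')\big)\ge2\phi^{v-3}.
\]

\emph{Case 3: $n\le3$.} Let $G$ be the cubic graph in Lemma \ref{closed}, with $V=v+n-2\ge6$ vertices. By that lemma, the assertion is equivalent to $\Delta(G)\ge2\phi^{V-5}$. If $G$ has no $2$-edge cut, it is $3$-connected, and Theorem \ref{monotone} gives
\[
\Delta(G)\ge2\phi^{3V/2-8}\ge2\phi^{V-5}.
\]
Otherwise, cut one edge of a $2$-edge cut at its midpoint. This gives a graph with boundary with $V$ trivalent vertices, in which the other edge is an internal bridge. Each side of the bridge has at most $V-2<v$ trivalent vertices, so the argument of Case 1 applies. It yields $\phi\,\Delta(G)\ge2\phi^{V-4}$.
\end{proof}

Theorem \ref{doubling} is the combination of Propositions \ref{weak} and \ref{strict}.

\begin{proof}[Proof of Theorem \ref{main}]
For connected $G$, the inequality and the planar case are (\ref{closedineq}) and the sentence following it. If $G$ is connected and non-planar, cut one edge at its midpoint and apply Lemma \ref{closed} and Proposition \ref{strict}. This gives $\Delta(G)\ge2\phi^{V-5}$.

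Both terms of (\ref{defect}) are multiplicative over components, and the first is strictly positive on each component by (\ref{closedineq}). So the inequality holds for disconnected graphs as well, and it is strict exactly when it is strict for some component.

For sharpness, insert a pair of parallel edges into an edge of a cubic graph. This adds two vertices and three edges, and multiplies the flow polynomial by $Q-2$. Since $(-\phi)^3(z-2)=(w-2)^2=\phi^2$, it multiplies $\Delta$ by $\phi^2$. Starting with $K_{3,3}$ and using (\ref{K33}), we obtain $\Delta=2\phi^{V-5}$ for every even $V\ge6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{converse}]
The Galois conjugate of $\Delta(G)$ is $\phi^{-E}F_G(\phi+2)-F_G(\phi+1)^2$, and it vanishes exactly when $\Delta(G)$ does. If $G$ is connected, then $F_G$ has degree $E/3+1$, so it determines $E$ and hence $\Delta(G)$.
\end{proof}

\begin{remark}
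The growth rate $\phi^E$ in Theorem \ref{monotone} cannot be improved. The M\"obius ladder $M_k$ with $k\ge3$ rungs is $3$-connected and non-planar, and it has $3k$ edges. Its flow polynomial is $(Q-2)^k+(Q-1)(Q-3)^k-(-1)^k$, cf.\ \cite{CS}. Substitution gives
\[
\Delta(M_k)=\phi^{3k-3}-2\phi^{2k-1}+2\phi^k-1,
\]
so $\phi^{-E}\Delta(M_k)$ tends to $\phi^{-3}$.
\end{remark}

\section{The Yamada polynomial for arbitrary vertex degrees}\label{spatial}

For the Yamada polynomial, Tutte's linear relation holds exactly, and doubling produces an identity. Put $x=e^{\pi i/5}$ and $y=e^{-2\pi i/5}$; these correspond to $Q=\phi+2$ and $Q=\phi+1$. In the notation of Section \ref{yamadadef}, \cite[Theorem 3.1]{AK2} states that
\begin{equation}\label{AKyamada}
\tR_G(x)=\phi^{3v/2}\,\tR_G(y)^2
\end{equation}
for a ribbon graph with $v$ trivalent vertices and all other vertices of degree two.

Let $H$ be a diagram in the upper half-plane, not necessarily connected, with $v$ vertices, all trivalent, and $n$ endpoints on the boundary line. Closed curves are allowed. Divide the endpoints into consecutive groups $I_1,\dots,I_k$, where $k\ge1$ and groups may be empty. Let $G$ be the ribbon graph obtained by joining each group, without crossings, to a new vertex below the line. Every ribbon graph has such a presentation: pull the vertices of degree other than three down, over the rest of the diagram. The number $E=(3v+n)/2$ counts the edges of $G$, omitting closed curves without vertices.

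Let $DH$ be the union of $H$ and its image under rotation through $\pi$ about the boundary line. Let $c_i$ be a small untwisted circle surrounding the strands of $DH$ that pass through $I_i$. For a set of indices $S$, let $c_S$ be the union of the $c_i$ with $i\in S$.

\begin{theorem}\label{yamada}
For every ribbon graph $G$ in $\mathbb R^3$, presented as above,
\begin{equation}\label{general}
\tR_G(e^{\pi i/5})=\frac{\phi^{E}}{(\phi+2)^{k-1}}\sum_{S\subseteq\{2,\dots,k\}}\phi^{|S|}\,\tR_{DH\cup c_S}(e^{-2\pi i/5}).
\end{equation}
\end{theorem}

When $G$ has just one vertex of degree other than three, we may take $k=1$, and the formula reads $\tR_G(x)=\phi^E\,\tR_{DH}(y)$. When $n=0$ it reduces to (\ref{AKyamada}). The weighted circles are an instance of Lickorish's encircling technique \cite{L}. Pairing two copies of a graph at vertices of high degree is in the spirit of Yokota's invariant \cite{Yo}, and earlier golden identities for planar graphs with boundary are due to Hall \cite{H}.

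\begin{proof}
Suppose three diagrams differ inside a disk as $\Gamma_0,\Gamma_1,\Gamma_2$ do in Section \ref{inequality}, drawn without crossings. Tutte's linear relation, the Galois conjugate of the planar case of Lemma \ref{linear}, gives
\begin{equation}\label{tutte}
\tR_{\Gamma_0}(y)=\phi^{-1}\tR_{\Gamma_1}(y)-\phi^{-2}\tR_{\Gamma_2}(y).
\end{equation}
By contraction-deletion, a $4$-valent vertex then equals $\phi^{-1}$ times the sum of its two smoothings. Since $\phi^{-1}=y+y^{-1}$, the rule (\ref{skein}) at $q=y$ becomes the Kauffman bracket relation with variable $-y^{-1}$ and loop value $\phi$. In particular, a small circle around a single strand contributes the factor $-y^4-y^{-4}=-\phi^{-1}$.

Denote the right side of (\ref{general}) by $Z(H)$. We use induction on $n$. Suppose some group contains two neighboring endpoints. Form $H_Y$ by merging the two strands at a new trivalent vertex, whose third edge runs to the line. Form $H_\cup$ by joining the two strands to each other. Both have fewer endpoints than $H$, and their values of $E$ are $E+1$ and $E-1$. Let $G_Y$ and $G_\cup$ be the corresponding ribbon graphs. Contraction-deletion on the new edge gives
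\[
\tR_{G_Y}(x)=\tR_G(x)-\tR_{G_\cup}(x).
\]
After sliding the circles $c_i$ slightly upward, the diagrams $DH_Y\cup c_S$, $DH\cup c_S$ and $DH_\cup\cup c_S$ differ as $\Gamma_0,\Gamma_1,\Gamma_2$. Multiplying (\ref{tutte}) by $\phi^{E+1}$ and taking the weighted sum over $S$ gives
\[
Z(H_Y)=Z(H)-Z(H_\cup).
\]
So the formula for $H$ follows from the formulas for $H_Y$ and $H_\cup$.

It remains to treat the case where each group has at most one point. If $|I_i|=1$ for some $i\ge2$, then $G$ has a univalent vertex and $\tR_G=0$. In $Z(H)$, the terms with and without $c_i$ cancel, because $1+\phi\cdot(-\phi^{-1})=0$.

Otherwise $c_2,\dots,c_k$ are split unknots. Each contributes $1+\phi^2=\phi+2$, so $Z(H)=\phi^E\,\tR_{DH}(y)$. If $|I_1|=1$, every resolution of $G$ and of $DH$ has a bridge, and both sides vanish. If $I_1$ is empty, $DH$ is the split union of $H$ and its turned-over copy. Then $\tR_{DH}=\tR_G^{\,2}$, and (\ref{general}) is (\ref{AKyamada}).
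\end{proof}

\end{document}
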